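\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb}

\def\itm#1{\item[\hspace{0.6mm}{\rm (#1)}]}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{definition}{Definition}[subsection]
\newenvironment{defi}{\begin{definition} \rm}{\end{definition}}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemm}[definition]{Lemma}
\newtheorem{coro}[definition]{Corollary}
\newtheorem{theo}[definition]{Theorem}
\newtheorem{construction}[definition]{Construction}
\newenvironment{cons}{\begin{construction} \rm}{\end{construction}}
\newtheorem{example}[definition]{Example}
\newenvironment{exam}{\begin{example} \rm}{\end{example}}
\newenvironment{proo}{{\flushleft \bf Proof :}}{\hfill $\square$ \vspace{5mm}}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
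\def\dd{{\rm d}}
\def\vol{{\rm vol}}
\def\clC{{\cal C}} \def\clO{{\cal O}} \def\clX{{\cal X}}
\def\bbA{{\mathbb A}} \def\bbC{{\mathbb C}} \def\bbF{{\mathbb F}}
\def\bbG{{\mathbb G}} \def\bbP{{\mathbb P}} \def\bbQ{{\mathbb Q}}
\def\bbZ{{\mathbb Z}}
\def\cone{\widehat{X}_0}

\begin{document}

\begin{center}
{\bf \Large Birational automorphisms of finite order\\[1mm]
of hypersurfaces of small degree}

\vspace{6mm}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{7mm}

Let $X\subset\bbP^{n+1}$ be a smooth complex hypersurface of dimension
$n\geq 3$ and degree $d$, and let $\Bir(X)$ be its group of birational
automorphisms. When $d\geq n+1$ this group consists of linear maps, and it
is trivial for general $X$ (see \cite{MM}, \cite{Ko3}). When $d\leq 3$ it
is large: a quadric is rational, and each point of a cubic defines an
involution. Between these extremes lie Fano hypersurfaces of large index,
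and one would like to know how far the degree can drop before a very general
one acquires a birational symmetry of finite order. Up to now such
symmetries have been excluded only for $d>3n/4$. We prove that a
logarithmic degree is enough.

\medskip

\noindent {\bf Theorem~:} {\em Let $X$ be a very general complex Fano
hypersurface of dimension $n$ and degree $d\geq 15$. If $d\geq 3\log_2 n$,
then $\Bir(X)$ has no nontrivial element of finite order. For large $n$,
the constant $3$ may be replaced by any number greater than
$1/\log_2\frac{1+\sqrt5}{2}=1.44\dots$}

\medskip

The statement appears as corollary~\ref{main}. It follows from a sharper
criterion, theorem~\ref{criterion}, which also gives examples over number
fields. Let us compare it with earlier work and indicate the method.

The Noether--Fano method shows that $\Bir(X)$ is trivial for general $X$
when $d=n\geq 14$ (Pukhlikov \cite{Pu}). For smaller degrees, the best
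result we know is due to Chen, Ji and Stapleton \cite{CJS}: the group is
torsion-free if $d\geq 3\lceil (n+3)/4\rceil$ and $n$ is even, or if
$d\geq 5\lceil (n+3)/6\rceil$ and $n$ is odd. In degree $30$, for instance,
this requires $n<40$, whereas our criterion reaches $n=31841$. The
rationality problem has left the linear range behind. Schreieder \cite{Sch}
proved stable irrationality for $d\geq\log_2n+2$, and it is now known in
all dimensions for $d\geq 5$ (Hotchkiss \cite{Ho}) and for $d=4$
(B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ}). However, the
special fibres of \cite{Sch} and \cite{Ho} are quadric bundles, which have
many involutions. Non-ruledness of hypersurfaces is the subject of the
recent preprint \cite{Fi}. We have not compared its constructions with ours,
and we claim no priority for the non-ruledness implied by our theorem.

The general plan is that of \cite{CJS}. We reduce $X$ modulo $p$ to a
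variety without birational automorphisms. A finite group then acts trivially
on the special fibre, so it is a $p$-group, and we conclude by using two
primes. As in Koll\'ar \cite{Ko1} and Chen--Stapleton \cite{CS2}, the
special fibre is rigid because it carries differential forms. Our special
fibre has the equation
$$
\sum_i y_i^p\,g_i(x)+h(x)+w^{d-1}(w+x_1)=0 ,
$$
where the $g_i$ are squarefree monomials. There are exponentially many such
monomials, which is also the source of the logarithm in \cite{Sch}. The
price is a singular locus of large dimension, which we do not resolve. Two
arguments take the place of a resolution. An identity for the Cartier
operator shows that the forms are regular on all birational models. A bound
on the multiplicities, combined with the trace method of \cite{CS1}, shows
that every birational automorphism specializes. We do not prove that
$\Bir(X)$ is trivial, and we say nothing about fixed $d$ and arbitrarily
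large $n$.

Section~1 contains the specialization theorem, and section~2 the study of
the special fibre. The theorem is deduced in section~3, which ends with
some examples.

\section{Specialization of birational automorphisms}

In sections 1 and 2, $k$ is an algebraically closed field of characteristic
$p>0$. A {\em function field} is a finitely generated extension of $k$, and
differential forms are taken relative to $k$. A function field is
{\em ruled} if it has the form $M(t)$ with $k\subset M$ and $t$
transcendental over $M$.

\subsection{Definitions and standard facts} \label{facts}

The following three facts are classical.

\begin{trivlist}
\itm{i} A {\em prime divisor} of a function field $L$ is the local ring of
a normal model of $L$ at a point of codimension one. If $L\subset L'$ are
function fields and $\clO'$ is a prime divisor of $L'$, then $\clO'\cap L$
is either $L$ or a prime divisor of $L$ (\cite{ZS}, chapter VI).
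\itm{ii} Let $S$ be a regular local ring of dimension $s\geq 2$ with
residue field $\kappa$. Let $\clO$ be a discrete valuation ring with the
same fraction field, dominating $S$, whose residue field has transcendence
degree $s-1$ over $\kappa$. Then this residue field has the form $M(t)$,
with $M$ finitely generated over $\kappa$ and $t$ transcendental
(Abhyankar \cite{Ab}, proposition 3; see also \cite{Ko2}, VI.1).
\itm{iii} Let $u_1,\dots,u_N$ be a $p$-basis of a function field $L$. Any
differential form is written uniquely as
$$
\beta=\sum_{\alpha,I} c_{\alpha,I}^p\,u^\alpha\dlog u_I ,
\qquad c_{\alpha,I}\in L,\quad 0\leq\alpha_j<p ,
$$
where $\dlog u_I=\bigwedge_{j\in I}\dd u_j/u_j$. If $\beta$ is closed, its
image under the Cartier operator is $\clC\beta=\sum_I c_{0,I}\dlog u_I$.
This does not depend on the $p$-basis (\cite{Ka}, \S~7).
\end{trivlist}

\begin{defi}
\begin{trivlist}
\itm{i} A form $\beta\in\Omega^i_L$ is {\em regular} at a prime divisor
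$\clO$ if it lies in $\Omega^i_\clO$. It is {\em unramified} if it is
regular at all prime divisors of $L$.
\itm{ii} A polynomial $g\in k[t_1,\dots,t_s]$ is {\em $F$-pure} at
$\xi\in k^s$ if $g^{p-1}$ is not in the ideal generated by the
$(t_j-\xi_j)^p$. (The name comes from Fedder's criterion \cite{Fe}.) A
polynomial is {\em multilinear} if all its monomials are squarefree.
\end{trivlist}
\end{defi}

\begin{lemm} \label{unram}
Let $L\subset L'$ and $M$ be function fields.
\begin{trivlist}
\itm{i} An unramified form of $L$ is unramified as a form of $L'$.
\itm{ii} If $[L':L]<p$, the trace $\Omega^i_{L'}\to\Omega^i_L$ preserves
unramified forms.
\itm{iii} Every unramified $i$-form of $M(t)$ lies in $\Omega^i_M$.
\end{trivlist}
\end{lemm}

\begin{proo}
(i) follows from \ref{facts}(i).

\smallskip

\noindent (ii) Let $\clO$ be a prime divisor of $L$, with uniformizer $t$.
As the degree is less than $p$, the extension is separable and tamely
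ramified at $\clO$. After an \'etale base change, the integral closure of
$\clO$ is therefore a product of rings $\clO[s]/(s^e-t)$ with $p\nmid e$.
The regular forms on such a ring are combinations of the $s^j$ and
$s^j\dd s$, $0\leq j<e$, with regular forms on $\clO$ as coefficients. The
only nonzero traces among these are $\Tr(1)=e$ and
$\Tr(s^{e-1}\dd s)=\dd t$.

\smallskip

\noindent (iii) The local rings of $\bbP^1_M$ at closed points are prime
divisors. So the form is a global section of
$(\Omega^i_M\otimes\clO_{\bbP^1_M})\oplus
(\Omega^{i-1}_M\otimes\Omega^1_{\bbP^1_M/M})$, and the second summand has
no sections.
\end{proo}

The Cartier operator was used to extend differential forms by Kawakami
\cite{Kaw}. We need the following elementary criterion.

\begin{lemm} \label{cartier}
Let $\clO$ be a prime divisor of $L$ and $\theta\neq 0$ a form of $L$.
Suppose that there are a nonzero element $G$ of the maximal ideal and a unit
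$H\in\clO^\times$ such that $G\theta$ is closed and
$\clC(G\theta)=H\theta$. Then $\theta$ is regular at $\clO$.
\end{lemm}

\begin{proo}
Let $v$ be the valuation. Choose a $p$-basis $u_1,\dots,u_N$ of $L$ such
that $u_1$ is a uniformizer and $u_2,\dots,u_N$ lift a $p$-basis of the
residue field. Let $\ord\beta$ be the least valuation of a coefficient of
$\beta$ in the basis $(\dlog u_I)$. In the notation of \ref{facts}(iii),
$$
\ord\beta=\min_{\alpha,I}\,\big(p\,v(c_{\alpha,I})+\alpha_1\big) .
$$
Hence $p\ord(\clC\beta)\geq\ord\beta$ if $\beta$ is closed. For
$\beta=G\theta$ this gives $p\ord\theta\geq v(G)+\ord\theta$. So
$\ord\theta>0$, and $\theta$ is regular.
\end{proo}

\begin{lemm} \label{fpure}
Let $g\in k[t_1,\dots,t_s]$ and $\xi\in k^s$.
\begin{trivlist}
\itm{i} If the restriction of $g$ to an affine subspace through $\xi$ is
$F$-pure at $\xi$, so is $g$.
\itm{ii} If $g\neq0$ and its homogeneous part of lowest degree is
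multilinear, then $g$ is $F$-pure at $0$.
\itm{iii} Let $d\geq s$. Among polynomials of degree $\leq d$, those which
are not $F$-pure at $0$ form a closed subset of codimension at least $2^s$.
\end{trivlist}
\end{lemm}

\begin{proo}
(i) is immediate. For (ii), take the lexicographically first monomial of the
part of lowest degree. Its $(p-1)$-th power occurs in $g^{p-1}$, and all
its exponents are less than $p$. In (iii), the subset is a closed cone. By
(ii), it meets the space of multilinear polynomials, which has dimension
$2^s$, only at the origin.
\end{proo}

\subsection{Specialization}

Let $R$ be a complete discrete valuation ring with residue field $k$,
fraction field $K$ and uniformizer $\pi$. Let $\clX\subset\bbP^{n+1}_R$ be
a hypersurface whose special fibre is an integral hypersurface $X_0$. The
generic fibre $X$ is then geometrically integral. The local ring $\clO$ of
$\clX$ at the generic point of $X_0$ is a discrete valuation ring with
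uniformizer $\pi$ and residue field $k(X_0)$.

The idea of specializing birational maps by comparing $X_0$ with the other
divisors over $\clX$ goes back to Matsusaka and Mumford \cite{MaMu}. In
\cite{CJS} these divisors are shown to be ruled or separably uniruled,
using explicit resolutions. We make do with a weaker property, which depends
only on the multiplicities.

\begin{prop} \label{local}
Assume that $X_0$ has multiplicity at most $\mu$ at every closed point. Let
$\clO'\neq\clO$ be a discrete valuation ring with fraction field $K(X)$,
dominating $R$, whose residue field $\kappa'$ has transcendence degree $n$
over $k$. Then $\kappa'$ has a ruled subfield of index at most $\mu$.
\end{prop}

\begin{proo}
Let $z\in X_0$ be the centre of $\clO'$ and $Z$ its closure. Since
$\clO'\neq\clO$ we have $\dim Z\leq n-1$. Fix a smooth closed point $q$ of
$Z$. Choose $c\in\bbP^{n+1}(k)$ outside $X_0$, outside the tangent cone of
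$X_0$ at $q$, outside the tangent space of $Z$ at $q$, and outside the
lines joining $q$ to the other points of $Z$. This is possible because all
these sets have dimension at most $n$. The projection from a lift of $c$ to
$R$ is a finite morphism $\rho\colon\clX\to\bbP^n_R$.

The fibre of $Z\to\rho(Z)$ through $q$ is a single reduced point. So this
map is birational, that is, $\kappa(z)=\kappa(\rho(z))$. Over an affine
neighbourhood of $\rho(q)$, the scheme $\clX$ is defined by a monic equation
$\Phi(T)=0$. The line through $c$ and $q$ meets $X_0$ at $q$ with
multiplicity at most $\mu$. Thus one of the first $\mu$ divided derivatives
of $\Phi$ is nonzero at $q$, and hence at $z$. In other words, the element
$T(z)\in\kappa(\rho(z))$ is a root of multiplicity $e\leq\mu$ of the
reduction of $\Phi$.

Let $\clO''=\clO'\cap K(\bbP^n)$, with residue field $\kappa''$. This ring
dominates the local ring $S$ of $\bbP^n_R$ at $\rho(z)$. By Hensel's lemma,
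$\Phi=\Phi_1\Phi_2$ over the completion of $\clO''$, where $\Phi_1$ is
monic of degree $e$ and the reduction of $\Phi_2$ does not vanish at $T(z)$.
In the completion of $\clO'$ the element $\Phi_2(T)$ is a unit, so
$\Phi_1(T)=0$. Since $T$ generates $K(X)$ over $K(\bbP^n)$, the extension of
completed fields has degree at most $e$. Therefore
$[\kappa':\kappa'']\leq\mu$.

Finally, $S$ is regular of dimension $n+1-\dim Z\geq 2$, and $\kappa''$ has
transcendence degree $n-\dim Z$ over its residue field. So $\kappa''$ is
ruled by \ref{facts}(ii).
\end{proo}

\begin{theo} \label{spec}
Assume that, for some integer $\mu$,
\begin{trivlist}
\itm{a} $X_0$ has multiplicity at most $\mu$ at every closed point;
\itm{b} $k(X_0)$ has no ruled subfield of index at most $\mu$;
\itm{c} $\Bir(X_0)$ is trivial.
\end{trivlist}
Then every finitely generated subgroup of $\Bir(X)$ is residually a finite
$p$-group. If $X$ is defined over a countable subfield $F\subset K$, the
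same holds for $\Bir(X_\bbC)$, for any embedding of $F$ in $\bbC$.
\end{theo}

\begin{proo}
Let $\Gamma$ be a finitely generated group of $K$-automorphisms of $K(X)$.
For $\sigma\in\Gamma$, the ring $\sigma(\clO)$ dominates $R$ and its residue
field is $k$-isomorphic to $k(X_0)$. By (a), (b) and
proposition~\ref{local}, we have $\sigma(\clO)=\clO$. Let $\Gamma_j$ be the
kernel of the action of $\Gamma$ on $\clO/\pi^j\clO$. Then
$\bigcap_j\Gamma_j=1$, and $\Gamma_1=\Gamma$ by (c). For $j\geq 1$ and
$\sigma\in\Gamma_j$, the operator $(\sigma-1)/\pi^j$ induces a derivation of
$k(X_0)$. This embeds $\Gamma_j/\Gamma_{j+1}$ in the additive group of
derivations, which is killed by $p$. If $\Gamma_j$ has finite index it is
finitely generated, so $\Gamma_j/\Gamma_{j+1}$ is finite. By induction all
the $\Gamma/\Gamma_j$ are finite $p$-groups.

Now let $\Gamma\subset\Bir(X_\bbC)$ be finitely generated. It is defined
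over a finitely generated extension $F'$ of $F$. As $K$ is uncountable, it
has infinite transcendence degree over $F$, so $F'$ embeds over $F$ in a
finite extension $K'$ of $K$. Thus $\Gamma$ embeds in $\Bir(X_{K'})$. The
valuation ring of $K'$ is complete with residue field $k$, and the special
fibre is still $X_0$. So the first part applies.
\end{proo}

For a finite group, the fact that the kernel of the action on the special
fibre is a $p$-group can be found in \cite{CJS}, \S~2 and, in terms of
models of group schemes, in \cite{Ro}, proposition 1.1.3(iii).

\section{A rigid hypersurface in characteristic $p$}

Our aim here is to produce hypersurfaces of large dimension which satisfy
the assumptions of theorem~\ref{spec}. Throughout the section we assume that
$p\geq 7$, we fix integers $b$ and $r$, and we put
$$
m=p-1,\qquad 2\leq b\leq m,\qquad 1\leq r\leq\binom{m}{b},\qquad
d=p+b,\qquad n=m+r-1 .
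$$
Note that $d$ and $d-1$ are nonzero in $k$. We will use three inequalities:
\begin{equation} \label{ineq}
m-1+r<2^{m-1},\qquad m-1+r<\binom{m-1+b}{b},\qquad
(m+1)(m+1+r)<\binom{2m}{m-2}.
\end{equation}
The first holds because $\binom{m}{b}\leq\frac{5}{16}2^m$ and
$m-1<\frac{3}{16}2^m$ for $m\geq 6$. The second holds because the monomials
of degree $b$ in $m$ variables include the squarefree ones and $m$ pure
powers. By the first, the left side of the third is at most
$(m+1)(2^{m-1}+1)$. For $m=6$ we have $231<495$. When $m$ increases by one,
this bound is multiplied by less than $3$ and $\binom{2m}{m-2}$ by more
than $3$.

\subsection{The equation}

\begin{cons} \label{eq}
Let $A=k[x,w,y]$, with $x=(x_1,\dots,x_m)$ and $y=(y_1,\dots,y_r)$, so that
there are $n+2$ variables. Choose distinct squarefree monomials
$g_1,\dots,g_r$ of degree $b$ in $x$. Let $V$ be the space of forms of
degree $d$ in $x$. For $h\in V$ we put
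$$
f=\sum_{i=1}^r y_i^p\,g_i(x)+h(x)+w^{d-1}(w+x_1) .
$$
We denote by $X_0\subset\bbP^{n+1}_k$ the hypersurface $f=0$ and by
$\cone\subset\bbA^{n+2}_k$ its cone. The derivatives $f_{y_i}$ vanish, and
$$
f_w=d\,\ell_0^{\,d-2}\,\ell_1,\qquad\mbox{where}\quad \ell_0=w,\quad
\ell_1=w+\frac{d-1}{d}\,x_1 .
$$
The restriction of $f$ to the hyperplane $\ell_j=0$ is
$$
F_j(x,y)=\sum_i y_i^p\,g_i(x)+h(x)+c_jx_1^d ,
$$
for a constant $c_j$ independent of $h$. \hfill $\square$
\end{cons}

\begin{prop} \label{generic}
For $h$ in a dense open subset of $V$, the following hold.
\begin{trivlist}
\itm{i} The derivatives $f_{x_1},\dots,f_{x_m},f_w$ form a regular sequence
in $A$. The cone $\cone$ is normal and integral.
\itm{ii} For $j=0,1$ and every $(\xi,\upsilon)\neq 0$ in $k^m\times k^r$,
the polynomial $F_j(x,\upsilon)$ is $F$-pure at $\xi$ and vanishes there to
order at most $b$.
\itm{iii} $X_0$ has multiplicity at most $b$ at every closed point.
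\itm{iv} The only projective transformation which preserves $X_0$ is the
identity.
\end{trivlist}
\end{prop}

\begin{proo}
(i) Let $\Sigma$ be the common zero locus of the derivatives. It lies in the
union of the hyperplanes $\ell_j=0$, and its part in $\ell_j=0$ lies in the
critical locus of $F_j$ in $\bbA^{m+r}$. For $\xi\neq 0$, the map
$V\to k^m$ which sends $h$ to its gradient at $\xi$ is surjective, because
$p\nmid d$. So for general $h$ the critical locus of $F_j$ has dimension at
most $r$ outside $x=0$. The locus $x=0$ also has dimension $r$. Thus
$\Sigma$ has codimension $m+1$ in $\bbA^{n+2}$, and the sequence is regular.
The hypersurface $\cone$ is smooth outside a subset of codimension
$m\geq2$, so it is normal. Being connected, it is integral.

\smallskip

\noindent (ii) If $\xi=0$, the part of lowest degree of $F_j(x,\upsilon)$
is $\sum\upsilon_i^pg_i$. It is nonzero and multilinear of degree $b$, so
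lemma~\ref{fpure}(ii) applies. If $\xi\neq 0$, by homogeneity we may assume
that $\xi_s=1$ for some $s$. Then $(\xi,\upsilon)$ depends on $m-1+r$
parameters. By lemma~\ref{fpure}(i) it is enough to check both properties
on the hyperplane $x_s=1$. Restriction to this hyperplane, followed by
Taylor expansion at $\xi$, identifies $V$ with the polynomials of degree
$\leq d$ in $m-1$ variables. Hence, for fixed $(\xi,\upsilon)$, the $h$ for
which $F$-purity fails have codimension at least $2^{m-1}$, by
lemma~\ref{fpure}(iii). Those for which the order exceeds $b$ have
codimension $\binom{m-1+b}{b}$. We conclude by the first two inequalities
in (\ref{ineq}).

\smallskip

\noindent (iii) A singular point $(\xi,\omega,\upsilon)\neq 0$ of $\cone$
lies on some hyperplane $\ell_j=0$, and this forces $(\xi,\upsilon)\neq0$.
The order of $f$ at this point is at most the order of $F_j(x,\upsilon)$
at $\xi$.

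\smallskip

\noindent (iv) Such a transformation is represented by a linear automorphism
$\tau$ with $f\circ\tau=f$. By (i), the constant vector fields which kill
$f$ are exactly the combinations of the $\partial/\partial y_i$. So $\tau$
preserves their span, and it has the form
$$
\tau(x,w,y)=\big(\lambda(x,w),\ \lambda'(x,w),\ By+\nu(x,w)\big),
$$
with $\lambda\colon k^{m+1}\to k^m$ surjective. Write
$\varphi(x_1,w)=w^{d-1}(w+x_1)$. For $y=0$, the equation $f\circ\tau=f$ reads
\begin{equation} \label{aut}
h(\lambda(x,w))-h(x)=\varphi(x_1,w)-\varphi(\lambda_1,\lambda')
-\sum_i\nu_i^p\,g_i(\lambda) .
\end{equation}
The right side does not involve $h$. The left side is a linear function
$\Lambda(h)$.

We claim that $\Lambda$ has rank at least $\binom{2m}{m-2}$, unless
$\lambda=\zeta x$ with $\zeta^d=1$. If $\lambda=\zeta x$ with
$\zeta^d\neq1$, then $\Lambda$ is injective and the claim is clear. If
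$\lambda$ is not a multiple of $x$, there is a linear form $e$ on $k^m$ such
that $e(\lambda)$ and $e(x)$ are not proportional. Let $\Pi\subset k^{m+1}$
be the hyperplane $e(x)=0$. For any form $h'$ of degree $d-1$, the
restriction of $\Lambda(eh')$ to $\Pi$ is $e(\lambda)h'(\lambda)$. Here
$e(\lambda)$ is nonzero on $\Pi$, and $\dim\lambda(\Pi)\geq m-1$. So the
rank is at least $\binom{d+m-3}{m-2}$, and the claim follows since
$d\geq m+3$.

The triple $(\lambda,\lambda',\nu)$ depends on $(m+1)(m+1+r)$ parameters.
By the claim and the third inequality in (\ref{ineq}), for general $h$
equation (\ref{aut}) forces $\lambda=\zeta x$ with $\zeta^d=1$. Replacing
$\tau$ by $\zeta^{-1}\tau$ we may assume that $\lambda=x$. Then
(\ref{aut}) becomes
$$
\varphi(x_1,w)-\varphi(x_1,\lambda')=\sum_i\nu_i^p\,g_i(x) .
$$
The right side has degree at most $p\leq d-2$ in $w$. Write
$\lambda'=\alpha w+\lambda''(x)$. The coefficients of $w^d$ and $w^{d-1}$
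give $\alpha^d=1$ and
$d\alpha^{d-1}\lambda''=(1-\alpha^{d-1})x_1$. Hence the left side lies in
$k[x_1,w]$. On the right side, the monomials $x_s^pg_i$ and $w^pg_i$ are
pairwise distinct, and each involves at least two of the variables $x_s$.
So $\nu=0$ and $\varphi(x_1,\lambda')=\varphi(x_1,w)$. Comparing the multiple
factors gives $\lambda''=0$, whence $\alpha^{d-1}=1$ and $\alpha=1$.
Finally $\sum(By)_i^p\,g_i=\sum y_i^p\,g_i$, so $B$ is the identity.
\end{proo}

From now on we fix $h$ as in proposition~\ref{generic}.

\subsection{Unramified forms}

Let $U$ be the smooth locus of $\cone$. Exterior product with $\dd f$
identifies $\Omega^i_U$ with the kernel of $\dd f\wedge$ on
$\Omega^{i+1}_{\bbA^{n+2}}|_U$. Put
$\dd x=\dd x_1\wedge\dots\wedge\dd x_m$ and $\vol=\dd x\wedge\dd w$. Since
$\dd f$ involves none of the $\dd y_i$, we have $\dd f\wedge\vol=0$. So
there is a unique regular $m$-form $\theta$ on $U$ with
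$\dd f\wedge\theta=\vol$. As $m$ is even, it is given by
$$
\theta=\frac{\dd x}{f_w}\, .
$$
Let $A_0=k[x,w,y_1^p,\dots,y_r^p]$, a subring of $A$ which contains $f$. It
is free over $A^p$, with basis the monomials in $x,w$ whose exponents are
less than $p$. For $G\in A_0$ we define $T(G)\in A$ by requiring $T(G)^p$
to be the coefficient of $(x_1\cdots x_mw)^{p-1}$ in $G$.

\begin{lemm} \label{formula}
Let $G\in A_0$.
\begin{trivlist}
\itm{i} At a point $q=(\xi,\omega,\upsilon)$, the value $T(G)(q)^p$ is the
coefficient of $(w-\omega)^{p-1}\prod_s(x_s-\xi_s)^{p-1}$ in the Taylor
expansion of $G(x,w,\upsilon)$.
\itm{ii} The form $G\theta$ is closed, and
$\clC(G\theta)=T(Gf^{p-1})\,\theta$.
\end{trivlist}
\end{lemm}

\begin{proo}
(i) Modulo $(w-\omega)^p$ and the $(x_s-\xi_s)^p$, the coefficients of
$G(x,w,\upsilon)$ in the monomial basis are congruent to their values at
$q$. Only the last monomial of the basis contributes to the given Taylor
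coefficient.

\smallskip

\noindent (ii) Let $S$ be the local ring of $\bbA^{n+2}$ at the generic
point of $\cone$. As $f_w$ is a unit in $S$, the elements $f,x,y$ form a
$p$-basis of $S$. The derivations $\partial/\partial y_i$ kill $f$, so they
are the same for this $p$-basis as for $x,w,y$. They also kill $G/f_w$.
Hence
$$
G/f_w=\sum_{j,\alpha}e_{j,\alpha}^p\,f^jx^\alpha,\qquad
e_{j,\alpha}\in S,\quad 0\leq j,\alpha_s<p .
$$
Let $e=e_{0,(p-1,\dots,p-1)}$. On $\bbA^{n+2}$ we consider the closed form
$$
\frac{G}{f_w}\,\dlog f\wedge\dd x=\frac{Gf^{p-1}}{f^p}\,\vol .
$$
Its image under $\clC$ is $e\dlog f\wedge\dd x$ by the left side, and
$T(Gf^{p-1})\vol/f$ by the right side. So $e=T(Gf^{p-1})/f_w$. On $\cone$,
the functions $x,y$ form a $p$-basis and
$G\theta=\sum_\alpha e_{0,\alpha}^p\,x^\alpha\dd x$. This form is closed,
and its image under $\clC$ is $e\,\dd x$.
\end{proo}

We give weight $1$ to all the variables and to their differentials. Let $E$
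be the Euler vector field, which is tangent to $\cone$, and let $\iota_E$
denote contraction. The form $\theta$ has weight $m+1-d=-b$. So if $P\in A$
is homogeneous of degree $b$, the form $P\,\iota_E\theta$ is invariant under
$\bbG_m$ and is killed by $\iota_E$. It is therefore the pullback of a
rational $(m-1)$-form $\eta_P$ on $X_0$. Contracting the relations
$\dd f\wedge\vol=0$ and $\dd f\wedge\theta=\vol$ with $E$, we obtain
\begin{equation} \label{euler}
\dd f\wedge\iota_E\vol=bf\,\vol\ \mbox{ on }\bbA^{n+2},\qquad
\dd f\wedge\iota_E\theta=-\iota_E\vol\ \mbox{ on }U .
\end{equation}
In particular $\eta_P\neq 0$ for $P\neq 0$, and $\eta_P=(P/P')\,\eta_{P'}$.

\begin{theo} \label{forms}
The unramified $(m-1)$-forms of $k(X_0)$ are exactly the forms $\eta_P$,
where $P\in A$ is homogeneous of degree $b$.
\end{theo}

\begin{proo}
We prove three assertions in turn.
\begin{trivlist}
\itm{1} If $Y\to\cone\setminus\{0\}$ is a birational morphism with $Y$
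normal, then $\theta$ is regular along every prime divisor $D\subset Y$.
\itm{2} The forms $\eta_P$ are unramified.
\itm{3} Every $(m-1)$-form which is regular on the smooth locus of $X_0$
is one of the $\eta_P$.
\end{trivlist}

Assertion (1) is clear if the image of $D$ meets $U$. Otherwise $f_w$
vanishes on $D$, and so does one of the linear forms $\ell_j$. Let
$q=(\xi,\omega,\upsilon)$ be a closed point in the image of $D$. Then
$\ell_j(q)=0$ and $(\xi,\upsilon)\neq 0$. Use $x-\xi$ and $\ell_j$ as
coordinates centred at $(\xi,\omega)$. We have
$$
\ell_j^{\,p-1}f(x,w,\upsilon)^{p-1}\equiv
\ell_j^{\,p-1}F_j(x,\upsilon)^{p-1}\pmod{\ell_j^{\,p}} .
$$
By proposition~\ref{generic}(ii), this polynomial is not in the ideal
generated by the $p$-th powers of the coordinates. That ideal is also
generated by $(w-\omega)^p$ and the $(x_s-\xi_s)^p$. By
lemma~\ref{formula}(i), there is then a monomial $G'$ in $x-\xi$ and
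$w-\omega$ such that
$$
H=T(Gf^{p-1}),\qquad\mbox{with}\quad G=G'\ell_j^{\,p-1},
$$
does not vanish at $q$. So $H$ is a unit at the generic point of $D$, while
$G$ vanishes on $D$. Since $\clC(G\theta)=H\theta$ by
lemma~\ref{formula}(ii), we conclude by lemma~\ref{cartier}.

For (2), realize a prime divisor of $k(X_0)$ as a divisor $D_0$ on a normal
variety $Y_0$ with a birational morphism to $X_0$. Let $Y\to Y_0$ be the
pullback of the $\bbG_m$-torsor $\cone\setminus\{0\}\to X_0$, and $D$ the
preimage of $D_0$. The vector field $E$ is regular on $Y$. By (1), the form
$P\,\iota_E\theta$ is regular along $D$. As $Y\to Y_0$ is smooth, $\eta_P$
is regular along $D_0$.

For (3) we use the complex $(\Omega^\bullet_A,\dd f\wedge)$. It is the tensor
product of the Koszul complex of $f_{x_1},\dots,f_{x_m},f_w$ with the
exterior algebra on the $\dd y_i$. By proposition~\ref{generic}(i), it is
exact in degrees $\leq m$, and its cohomology in degree $m+1$ is generated
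by $\vol$. Let $\eta$ be a form as in (3), pulled back to $U$. Since $\cone$
is normal, $\dd f\wedge\eta$ is the restriction of a polynomial $m$-form
$\beta$, which we may take homogeneous of weight $d$. Then
$\dd f\wedge\beta=f\gamma$, where $\gamma$ is an $(m+1)$-form of weight $d$
with $\dd f\wedge\gamma=0$. There are no nonzero polynomial forms of
positive degree and weight $0$, so the complex has no coboundaries of weight
$d$ in degrees $m$ and $m+1$. Hence $\gamma=-bP\,\vol$ for some $P$ of
degree $d-m-1=b$. By (\ref{euler}), the $m$-form $\beta+P\,\iota_E\vol$ is
killed by $\dd f\wedge$, so it is zero. By (\ref{euler}) again,
$\dd f\wedge\eta=\dd f\wedge P\,\iota_E\theta$ on $U$. Thus $\eta=\eta_P$.

An unramified form is regular in codimension one, hence on the smooth locus
of $X_0$. So (2) and (3) prove the theorem.
\end{proo}

\subsection{Rigidity}

The first consequence follows the argument of \cite{CS2}.

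\begin{coro} \label{bir}
The group $\Bir(X_0)$ is trivial.
\end{coro}

\begin{proo}
A birational automorphism $\sigma$ acts linearly on the space of unramified
$(m-1)$-forms. By theorem~\ref{forms}, there is a linear automorphism
$P\mapsto\sigma P$ of the space of forms of degree $b$ such that
$\sigma^*(P/P')=\sigma P/\sigma P'$. So $\sigma$ is induced by a projective
transformation of the $b$-th Veronese embedding. It is therefore an
automorphism of $X_0$ with $\sigma^*\clO(b)\simeq\clO(b)$. The Picard group
of a hypersurface of dimension at least $3$ is freely generated by
$\clO(1)$ (\cite{SGA2}, XII.3.7). Hence $\sigma^*\clO(1)\simeq\clO(1)$ and
$\sigma$ is linear. We conclude by proposition~\ref{generic}(iv).
\end{proo}

The second is an adaptation of the trace argument of \cite{CS1}, \S~2. There
the forms are required to separate $2b$ points. We save a factor $2$ by
treating collinear points separately.

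\begin{prop} \label{ruled}
The field $L=k(X_0)$ has no ruled subfield of index at most $b$.
\end{prop}

\begin{proo}
Let $u=(u_1,\dots,u_{n+1})$ be the coordinates of $X_0$ in the chart
$x_1=1$, so that $L=k(u)$. Put $\eta=\eta_{x_1^b}$. By theorem~\ref{forms},
$Q(u)\eta$ is unramified for every polynomial $Q$ of degree at most $b$.

Suppose that $M(t)\subset L$ is a ruled subfield of index $e\leq b$. The
extension is separable since $e<p$. Let $N$ be a separable closure of the
rational function field $M(t_1,t_2)$. For $a=1,2$, let
$\sigma_{a,1},\dots,\sigma_{a,e}$ be the $M$-embeddings $L\to N$ which send
$t$ to $t_a$. The $2e$ points $z_{a,j}=\sigma_{a,j}(u)$ of $N^{n+1}$ are
distinct. As $N$ is separable over $\sigma_{a,j}(L)$, the forms
$\sigma_{a,j}(\eta)\in\Omega^{m-1}_N$ are nonzero. By lemma~\ref{unram},
the trace of $Q(u)\eta$ lies in $\Omega^{m-1}_M$. So it has the same image
under $t\mapsto t_1$ and $t\mapsto t_2$, which means that
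\begin{equation} \label{trace}
\sum_{j=1}^e Q(z_{1,j})\,\sigma_{1,j}(\eta)=
\sum_{j=1}^e Q(z_{2,j})\,\sigma_{2,j}(\eta) .
\end{equation}
By linearity this holds for all $Q$ of degree at most $b$ with coefficients
in $N$.

Assume first that, for each $j\geq 2$, the point $z_{1,1}$ is not on the
line through $z_{1,j}$ and $z_{2,j}$. For each such $j$ choose a hyperplane
containing this line and not $z_{1,1}$. Choose one more hyperplane,
containing $z_{2,1}$ and not $z_{1,1}$. The product $Q$ of their equations
has degree $e$. It vanishes at all our points except $z_{1,1}$, and this
contradicts (\ref{trace}).

So for some $j\geq 2$ the point $z_{2,j}$ lies on the line through $z_{1,1}$
and $z_{1,j}$. This line is defined over a finite extension $M_1\subset N$
of $M(t_1)$. Hence $M_1(z_{2,j})=M_1(t')$, where $t'$ is one of the
coordinates of $z_{2,j}$. This field contains $\sigma_{2,j}(L)$, and in
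particular $t_2$, so $t'$ is transcendental over $M_1$. By
lemma~\ref{unram}(i) and (iii), the forms $\sigma_{2,j}(\eta)$ and
$\sigma_{2,j}(u_s\eta)$ lie in $\Omega^{m-1}_{M_1}$. The first is nonzero,
so $\sigma_{2,j}(u_s)\in M_1$ for all $s$. In particular $t'\in M_1$, a
contradiction.
\end{proo}

\section{Applications to complex hypersurfaces}

\subsection{The main theorem}

We call a complex hypersurface {\em very general} if it has an equation
whose coefficients are algebraically independent over $\bbQ$. This excludes
a countable union of proper closed subsets of the parameter space. We say
that a prime $p\geq 7$ is {\em good} for $(n,d)$ if
$$
\frac d2<p\leq d-2\qquad\mbox{and}\qquad
p-1\leq n\leq p-2+\binom{p-1}{d-p} .
$$

\begin{theo} \label{criterion}
Let $X\subset\bbP^{n+1}_\bbC$ be a very general hypersurface of degree $d$.
\begin{trivlist}
\itm{i} If $p$ is good for $(n,d)$, every finitely generated subgroup of
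$\Bir(X)$ is residually a finite $p$-group.
\itm{ii} If there are two good primes, $\Bir(X)$ is torsion-free.
\itm{iii} If there are two good primes, there is a number field $F$ and a
Zariski dense set of smooth hypersurfaces $X'\subset\bbP^{n+1}_F$ of degree
$d$ such that $\Bir(X'_\bbC)$ is torsion-free.
\end{trivlist}
\end{theo}

\begin{proo}
(i) Take $k=\overline{\bbF}_p$, $b=d-p$ and $r=n-p+2$. These satisfy the
conditions of section~2. By proposition~\ref{generic}(iii),
proposition~\ref{ruled} and corollary~\ref{bir}, the hypersurface $f=0$
satisfies the assumptions of theorem~\ref{spec} with $\mu=b$. Let $R$ be
the ring of Witt vectors of $k$. Each residue class of $R$ is uncountable,
so we can lift all the coefficients of $f$, including those which are zero,
to elements algebraically independent over $\bbQ$. The field $F$ that they
generate has an embedding in $\bbC$ which sends them to the coefficients of
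$X$. Now apply theorem~\ref{spec}.

\smallskip

\noindent (ii) By (i), the order of a torsion element is a power of each of
the two primes.

\smallskip

\noindent (iii) The forms $f_1$ and $f_2$ attached to the good primes $p_1$
and $p_2$ are defined over finite fields. Choose $F$ with places above $p_1$
and $p_2$ whose residue fields contain these finite fields. Consider the
forms with coefficients in the ring of integers of $F$ which reduce to $f_1$
and $f_2$ at these places. By the Chinese remainder theorem they make up a
coset of a subgroup of finite index. So they are Zariski dense, and so are
the smooth ones among them. Theorem~\ref{spec} applies to each of them, over
the completion of the maximal unramified extension at either place, and we
conclude as in (ii).
\end{proo}

\begin{coro} \label{main}
Let $X\subset\bbP^{n+1}_\bbC$ be a very general hypersurface of degree
$d\leq n+1$. Then $\Bir(X)$ is torsion-free in each of the following cases:
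\begin{trivlist}
\itm{i} $d\geq 15$ and $d\geq 3\log_2n$;
\itm{ii} $d\geq c\log_2n$, where $c>1/\log_2\frac{1+\sqrt5}{2}$ and $n$ is
large enough in terms of $c$.
\end{trivlist}
\end{coro}

\begin{proo}
Since $n\geq d-1$, it suffices to find two primes $p\geq 7$ with
$d/2<p\leq d-2$ and $\binom{p-1}{d-p}\geq n$. Let $D=d-1$. Let $H_2$ be the
binary entropy function, and put $\psi(s)=sH_2((1-s)/s)$, a concave function
on $[1/2,1]$. The standard estimate
$\binom{m}{b}\geq 2^{mH_2(b/m)}/(m+1)$ gives
\begin{equation} \label{entropy}
\binom{p-1}{d-p}\geq\frac{2^{D\psi(s)}}{D}\, ,\qquad s=\frac{p-1}{D}\, .
\end{equation}

(i) Assume first that $D\geq 40$. For $x\geq 25$ there is a prime strictly
between $x$ and $6x/5$ (Nagura \cite{Na}). Starting from $x=0.6D+1$ and
applying this twice, we obtain two primes with $0.6<s<0.88$. We have
$\psi(0.6)>0.55$ and $\psi(0.88)>0.505$, so $\psi(s)>1/2$ for both. By
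(\ref{entropy}), the binomial coefficient is at least
$2^{D/2}/D\geq 2^{d/3}\geq n$.

For $15\leq d\leq 40$ we use the table below. Its last row gives the values
of $\binom{p-1}{d-p}$ at the two ends of the range.
$$
\begin{array}{c|c|c|c|c|c|c}
p & 11 & 13 & 17 & 19 & 23 & 29\\ \hline
d & [15,18] & [15,22] & [19,29] & [23,33] & [30,40] & [34,40]\\ \hline
\mbox{left end} & 210 & 66 & 120 & 3060 & 170544 & 98280\\
\mbox{right end} & 120 & 220 & 1820 & 3060 & 26334 & 21474180
\end{array}
$$
These values are at least $2^{d/3}$. As binomial coefficients are
log-concave, the inequality holds throughout each range. Every $d$ between
$15$ and $40$ lies in two of the ranges.

\smallskip

\noindent (ii) For $s_0=(5+\sqrt5)/10$ we have
$\psi(s_0)=\log_2\frac{1+\sqrt5}{2}>1/c$. By the prime number theorem, when
$d$ is large there are two primes for which $s$ is as close to $s_0$ as we
like. Then (\ref{entropy}) gives $\binom{p-1}{d-p}\geq 2^{d/c}\geq n$.
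\end{proo}

\begin{coro}
Let $X$ be as in corollary~\ref{main}. Then $\bbC(X)$ is not a finite Galois
extension of any proper subfield containing $\bbC$. In particular, $X$ has
no dominant rational map of degree $2$ to any variety. Moreover, $X$ is not
birational to a fibration whose generic fibre is a conic, a quadric of
positive dimension, a nonzero abelian variety, a hyperelliptic curve, or a
del Pezzo surface of degree $1$ or $2$.
\end{coro}

\begin{proo}
A Galois group would be a nontrivial finite subgroup of $\Bir(X)$. Each of
the listed fibres has an involution defined over the function field of the
base, and this would be an involution of $\bbC(X)$.
\end{proo}

\subsection{Two examples}

\begin{exam}
Take $d=15$ and $n=77$, so that $X$ has Fano index $64$. The primes $13$ and
$11$ are good. In characteristic $13$ the special fibre is
$$
\sum_{1\leq i<j\leq 12}y_{ij}^{13}\,x_ix_j+h(x_1,\dots,x_{12})
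+w^{14}(w+x_1)=0 .
$$
In characteristic $11$ one uses $68$ of the $210$ squarefree monomials of
degree $4$ in ten variables. The following table gives, for a few degrees,
the largest dimension covered by theorem~\ref{criterion}(ii).
$$
\begin{array}{c|c|c|c|c}
d & 15 & 20 & 30 & 40\\ \hline
\mbox{good primes} & 11,\ 13 & 13,\ 17 & 19,\ 23 & 29,\ 31\\ \hline
n & 77 & 575 & 31841 & 14307179
\end{array}
$$
\end{exam}

\begin{exam}
The reduction at a single prime cannot exclude all torsion. Let $R$ be of
characteristic $0$ and contain a primitive $p$-th root of unity. Lift the
equation of construction~\ref{eq} to $R$ by lifting only the coefficients
of $h$. Theorem~\ref{spec} applies to the resulting hypersurface.
Multiplying the $y_i$ by $p$-th roots of unity defines an action of
$(\bbZ/p\bbZ)^r$. This action is faithful on the generic fibre and trivial
on the special fibre.
\end{exam}

\end{document}
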